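\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.05in]{geometry}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{problemintr}{Problem}
\newtheorem{theoremintr}[problemintr]{Theorem}
\newtheorem{corollaryintr}[problemintr]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\numberwithin{equation}{section}

\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Kn}{\mathrm{K}(n)}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Splitting patterns of quadratic forms via Morava K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The splitting pattern of a quadratic form is the set of dimensions of its anisotropic parts over all field extensions. The possible patterns were listed by Vishik in even dimensions up to $12$ and in odd dimensions up to $21$. We prove that in characteristic zero the pattern of every anisotropic form of dimension $m$ is given by an explicit formula with about $2\log_2m$ parameters. We realize the sets given by this formula under a regularity assumption on the parameters, and without this assumption for $m\le32$. In particular, we obtain all splitting patterns up to dimension $32$, and we show that the number of patterns in dimension $m$ is $m^{(1/2+o(1))\log_2m}$. The main tool is a descent statement for cycles on quadrics, which comes from rational elements in Morava K-theory.
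\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}
The generic splitting theory of Knebusch \cite{Kne} attaches to a quadratic form $q$ over a field $F$ its \emph{splitting pattern}
$$\Sigma(q)=\{\dim (q_K)_{\an}\mid K/F\text{ a field extension}\}.$$
The halves of the differences of consecutive elements, read from the top, are the higher Witt indices $i_1,i_2,\dots$ of $q$. A basic question of the theory is the following.

\begin{problemintr}\label{problem}
Determine the finite sets that occur as splitting patterns.
\end{problemintr}

Early results are due to Hurrelbrink--Rehmann \cite{HR} and Hoffmann \cite{Hof}. Vishik solved the problem for forms of even dimension $\le12$ and of odd dimension $\le21$ \cite{Vis04}. In arbitrary dimension, Karpenko determined the possible values of $i_1$ \cite{Kar03} and proved Vishik's conjecture on the dimensions of anisotropic forms in $I^n$ \cite{Kar04}. Further relations follow from Vishik's theorem on excellent connections \cite{Vis11}. In this paper we give a formula for the whole pattern of an arbitrary form. We write $\|x\|_r$ for the distance from $x$ to $2^{r+1}\mathbb Z$.

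\begin{definition}\label{def:datum}
A \emph{datum} of parity $\varepsilon\in\{0,1\}$ consists of an eventually constant sequence of integers $(\delta_r)_{r\ge1}$ with $0\le\delta_r\le2^r$ and $\delta_r\equiv\varepsilon\pmod2$, and a sequence $(t_r)_{r\ge1}$ with $t_r\in\{r+1,r+2,\dots,\infty\}$. Put $w_r=2^r-\delta_r$, and define numbers $\delta_{r,n}$ for $n\ge0$ by
$$\delta_{r,n}=\delta_r\ \text{ if } n<t_r,\qquad 2^r-\delta_{r,n}=2^{t_r}-\delta_{t_r,n}\ \text{ if } n\ge t_r.$$
For $r<n$ put $b(r,n)=2^n+2^s-2^{r+1}$, where $s\le n$ is maximal such that $\delta_{s-1,n-1}=\delta_{r,n-1}$. The set $\Sigma(\delta,t)$ consists of $\varepsilon$ and of the integers $x\equiv\varepsilon\pmod 2$, say $2^n<x\le2^{n+1}$, such that for all $r\ge1$
$$\|x\|_r\le\delta_{r,n},\qquad\text{and}\qquad \|x\|_r\le\delta_{r,n-1}\ \text{ if } r<n \text{ and } x\le b(r,n).$$
The datum is \emph{admissible} if for all $r$:
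\begin{enumerate}[label=(\alph*)]
\item $\delta_r\in\Sigma(\delta,t)$;
\item if $\delta_r=\delta_{r+1}$, then $t_{r+1}\le t_r$;
\item if $t_r=n<\infty$, then $w_n<w_r$ and $b(r,n)+w_r\in\Sigma(\delta,t)$.
\end{enumerate}
It is \emph{regular} if $w_{t_r}\le1$ whenever $t_r<\infty$.
\end{definition}

For an admissible datum, $\delta_r$ is the largest element of $\Sigma(\delta,t)$ not exceeding $2^r$. So there is a gap of radius $w_r$ around $2^r$. The formula says that this gap is repeated around all odd multiples of $2^r$ up to the point $b(r,t_r)$. From there on, its radius is that of the gaps around the odd multiples of $2^{t_r}$. There are no other gaps.

\begin{theoremintr}\label{thm:necessary}
Let $q$ be a quadratic form over a field of characteristic zero. Then $\Sigma(q)=\Sigma(\delta,t)$ for an admissible datum $(\delta,t)$.
\end{theoremintr}

\begin{theoremintr}\label{thm:realization}
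Let $(\delta,t)$ be an admissible datum. If it is regular, or if $\max\Sigma(\delta,t)\le32$, then $\Sigma(\delta,t)$ is the splitting pattern of a form over a field of characteristic zero.
\end{theoremintr}

\begin{corollaryintr}\label{cor:count}
The number $P(m)$ of splitting patterns of anisotropic forms of dimension $m$ over fields of characteristic zero satisfies
$$\log_2P(m)=\tfrac12(\log_2m)^2+O(\log m\,\log\log m).$$
\end{corollaryintr}

Thus Problem \ref{problem} is solved in characteristic zero up to dimension $32$. In higher dimensions it is reduced to deciding which non-regular admissible data occur. We leave this open, and we do not claim that all of them do.

\begin{example}
In dimension $14$ there are exactly eleven sequences of higher Witt indices:
\begin{gather*}
(6,1),\ (2,2,2,1),\ (2,1,1,2,1),\ (1,4,1,1),\ (1,2,4),\ (1,1,2,1,2),\ (1,1,2,1,1,1),\\
(1,1,1,2,2),\ (1,1,1,1,2,1),\ (1,1,1,1,1,2),\ (1,1,1,1,1,1,1).
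\end{gather*}
\end{example}

\begin{example}
If $q\in I^n$, then $\delta_r=0$ for $r<n$, and $t_r\ge n$ by (b). Hence $b(r,n)=2^{n+1}-2^{r+1}$, and the elements of $\Sigma(q)$ below $2^{n+1}$ have the form $2^{n+1}-2^i$. This is the theorem of \cite{Kar04}.
\end{example}

\subsection{Overview of the method}
The motivic decomposition of the quadric $Q$ of $q$ cuts the gaps of $\Sigma(q)$ into smaller intervals, which we call blocks. We follow the blocks through the generic splitting tower, from small dimensions to large ones, and determine when a block can break.

A first restriction comes from Steenrod operations on orthogonal Grassmannians. Here we use a version of Vishik's $J$-invariant \cite{Vis05} in the spirit of the intermediate $J$-invariants of Lavrenov--Sechin--Zhykhovich \cite{LSZ}; we prove the properties that we need.

This restriction is not sufficient, and the main step is a descent statement for cycles on $Q\times Q$ from $F(Q)$ to $F$ (Proposition \ref{prop:descent}). As in \cite{Kar04}, we lift such a cycle to $Q^3$. We then follow the principle used by Petrov--Wohlschlager--Zolotarev \cite{PWZ} for generic spinor torsors: rational elements of the split variety in a higher oriented theory carry information about Chow groups. In Morava K-theory the powers of the hyperplane class pair non-trivially, so one factor of $Q^3$ can be integrated out over $F$. A theorem of Lavrenov--Sechin \cite{LS} brings the result back to Chow motives.

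\subsection{Construction of the forms}
We realize a regular datum by a generic form $q$ satisfying the congruences
$$q\equiv\varphi_r+\pi_r\psi_r\pmod{I^{t_r}},$$
where $\dim\varphi_r=\delta_r$, the form $\pi_r$ is an $r$-fold Pfister form, and $\dim\psi_r$ is even. By Theorem \ref{thm:necessary}, a few specializations suffice to determine $\Sigma(q)$. The idea of using general restrictions to exclude extra gaps for a generic form is due to Vishik, see \cite[\S7]{Kar04}.

\section{Preliminaries}
In this section we restate the known structure of rational cycles on $Q\times Q$ in a notation that does not change along the splitting tower. All fields have characteristic zero, all forms are non-degenerate, and $\Ch$ denotes Chow groups modulo $2$.

\subsection{Kernels and labels}
For $m\in\Sigma(q)$ let $q_m$ be the anisotropic form of dimension $m$ in the generic splitting tower of $q$, and let $Q_m$ be its quadric. Then $\Sigma(q_m)=\Sigma(q)\cap[0,m]$. We denote by $m^-$ the predecessor of $m$ in $\Sigma(q)$. The open intervals $(m^-,m)$ are the \emph{shells} of $q$. We write $(c\pm w)$ for the open interval with center $c$ and radius $w$. The \emph{class} of a positive integer is its $2$-adic valuation, and the class of an interval is that of its center.

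Let $\dim q=m$. Over an algebraic closure, $\Ch(Q)$ has the standard basis $h^a,l_a$ with $0\le a<\lfloor m/2\rfloor$. We index it by the \emph{labels} $x=m-1-2a$ and put $h[x]=h^a$, $l[x]=l_a$. A cycle on a power of $Q$ \emph{contains} a monomial in this basis if the coefficient of the monomial is non-zero.

Suppose that $\dim(q_K)_{\an}=d$. Then $l[x]$ is rational over $K$ for $x>d$. The motive of the quadric of $(q_K)_{\an}$ is, up to a shift, the summand of the motive of $Q_K$ spanned by the basis elements with labels $x<d$, and this identification preserves labels \cite[\S72]{EKM}.

\subsection{Blocks and colors}
The next statement collects results of Vishik \cite[\S4]{Vis04} and Karpenko \cite{Kar04}; see \cite[\S73]{EKM}, where the cycles below appear as derivatives of primordial cycles.

\begin{proposition}\label{prop:blocks}
Let $q$ be anisotropic. Its shells are cut, at points congruent to $\dim q$ modulo $2$, into open intervals called \emph{blocks}, and the blocks are partitioned into \emph{colors}, so that the following holds. Blocks of one color have the same radius, and the top block of each color is a shell. Modulo products of powers of $h$, the rational cycles on $Q\times Q$ of codimension $\le\dim Q$ are exactly the sums of the cycles
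$$\theta(C;y,z)=\sum_{c\in C}\bigl(h[c+y]\times l[c+z]+l[c-y]\times h[c-z]\bigr).$$
Here $C$ is the set of centers of the blocks of one color, $w$ is their radius, and $w>y\ge z>-w$ with $y\equiv z\equiv w-1\pmod2$.
\end{proposition}

Different cycles $\theta(C;y,z)$ have no common monomials. The cycles $\theta(C;y,y)$ correspond to the indecomposable summands of the motive of $Q$.

We call an interval \emph{symmetric} if it is made up of blocks and the reflection in its center preserves these blocks and their colors. When $n$ is fixed, we write $x^*=2^{n+1}-x$.

\begin{lemma}\label{lem:excellent}
If $q$ is anisotropic of dimension $m$ and $2^n<m\le2^{n+1}$, then $(m^*,m)$ is symmetric.
\end{lemma}
\begin{proof}
By the theorem on excellent connections \cite{Vis11}, if $m^*<x<m$ and $\theta(C;y,y)$ contains $h[x]\times l[x]$, then it contains $l[x^*]\times h[x^*]$. Hence $c^*\in C$ for every $c\in C$ whose block meets $(m^*,m)$.
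\end{proof}

\begin{lemma}\label{lem:refine}
Every block of $q_{m^-}$ is a symmetric interval for $q_m$. Two blocks of $q_{m^-}$ of the same color are cut into colored blocks of $q_m$ in the same way, up to translation.
\end{lemma}
\begin{proof}
Let $(c\pm w)$ be a block of $q_m$ of color $C$ with $c<m^-$. The part of $\theta(C;w-1,1-w)$ with labels below $m^-$ is rational on $Q_{m^-}^2$. So it contains all monomials of some cycle $\theta(C';y+w-1,y-w+1)$ for $q_{m^-}$ with $c-y\in C'$. Therefore $e+y$ and $e-y$ belong to $C$ for all $e\in C'$.
\end{proof}

We say that a block of $q_{m^-}$, or its color, \emph{breaks at} $m$ if it is not a block of $q_m$. Such a block has radius at least $2$.

\section{Consequences of the Steenrod operations}
In this section we find the dimensions at which a shell can stop being the top block of its color.

Let $q$ be a possibly isotropic form of dimension $d+2j$ with $d\in\Sigma(q)$ and $j\ge1$. Choose $K/F$ with $\dim(q_K)_{\an}=d$. For a smooth projective $F$-variety $Y$, let $N(Y)$ be the quotient of $\Ch(Y_K)$ by the pushforwards from smooth projective varieties without points of odd degree \cite{Vis22}. These groups have products, pullbacks, pushforwards and Steenrod operations. We call an element \emph{rational} if it comes from $\Ch(Y)$. The group $N(Q)$ has the basis $h[x],l[x]$ with $x>d$, and $N(Y\times Q)=N(Y)\otimes N(Q)$. We put $h[x]=0$ in $N(Q)$ for $x<d$.

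Let $X$ be the variety of totally isotropic $j$-dimensional subspaces of $q$ (with both components if $d=0$). Let $P\subset X\times Q$ be the incidence variety and $p\colon P\to X$ the projection. Define $\zeta_\gamma\in N^{\gamma-1}(X)$ for $d<\gamma\le d+j$ by
$$[P]=1\times l[d+1]+\sum_\gamma\zeta_\gamma\times h[2\gamma-d-1].$$
Then $\zeta_\gamma=p_*(l[2\gamma-d-1])$ for $\gamma>1$. Multiplying $[P]$ by powers of $h$, we obtain rational elements
$$\Phi[x]=1\times l[x]+\sum_\gamma\zeta_\gamma\times h[2\gamma-x]\in N(X\times Q),\qquad x>d.$$

\begin{lemma}\label{lem:grass}
Write $q_K=q'\perp\mathbb H$, and let $X'\subset X_K$ be the corresponding fiber of $P\to Q$, which is the analogue of $X$ for $q'$.
\begin{enumerate}
\item The square-free monomials in the $\zeta_\gamma$ form a basis of $N(X)$, and $\deg\prod_\gamma\zeta_\gamma=1$.
\item The restriction $N(X)\to N(X')$ takes $\zeta_\gamma$ to $\zeta_\gamma$ for $\gamma<d+j$, and it is bijective in codimensions $<d+j-1$.
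\item We have $S^a(\zeta_\gamma)=\binom{\gamma-1}{a}\zeta_{\gamma+a}$ for $\gamma+a\le d+j$.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $\dim q=2$ is clear, so let $\dim q>2$. The motive of $X_K$ is the sum of $M(X')$, of $M(X')(d+j-1)$, and of a shift of the motive of the variety of totally isotropic $j$-dimensional subspaces of $q'$ \cite{CGM}. The last variety has no points of odd degree by Springer's theorem, so it does not contribute to $N(X)$.

The restriction of $P$ to $X'$ is the cone over the incidence variety of $q'$. Hence $\zeta_\gamma$ restricts to $\zeta_\gamma$ for $\gamma<d+j$, and $\zeta_{d+j}=[X']$ restricts to $0$. By induction on $j$ the restriction is surjective, and by counting ranks its kernel is the pushforward of $N(X')$. This proves (1) and (2).

Since $h^j=0$ in $N(P)$, the projective bundle formula shows that the tautological bundle has trivial Chern classes in $N(X)$. So the relative tangent bundle of $p$ has total Chern class $(1+h)^j$. Now (3) follows from the Riemann--Roch formula for $p$ and from $S(l_a)=l_a(1+h)^{\dim q-1-a}$ \cite[\S78]{EKM}.
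\end{proof}

\begin{definition}
We denote by $\Gamma_d(q)$ the set of those $\gamma$ for which $\zeta_\gamma$ is not rational. It does not depend on $K$.
\end{definition}

\begin{proposition}\label{prop:gamma}
Let $q$ be anisotropic, let $S=(c\pm w)$ be a shell, and put $d=c-w$, $\Gamma=\Gamma_d(q)$.
\begin{enumerate}
\item For $m\in\Sigma(q)$ with $m>d$ we have $\Gamma_d(q_m)=\{\gamma\in\Gamma\mid2\gamma-d\le m\}$.
\item If $\gamma\in\Gamma$, $\gamma-a>d$ and $\binom{\gamma-a-1}{a}$ is odd, then $\gamma-a\in\Gamma$.
\item If $\gamma\in\Gamma$, then $(d,2\gamma-d)$ is symmetric. The least element of $\Gamma$ is $c$.
\item If $\Gamma=\{c\}$ and $w\ge2$, then $S$ is the top block of a color.
\item If $\Gamma=\{c,\gamma\}$ with $\gamma>c$, then a rational cycle on $Q^3$ contains $h[2\gamma-d-1]\times h[c+w-1]\times l[d+1]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $X'$ be the generic fiber of $P\to Q$. A cycle on $X'$ extends to a cycle $\sum_a p^*(\alpha_a)h^a$ on $P$, so it is the restriction of $\alpha_0\in\Ch(X)$. By Lemma \ref{lem:grass}(2), for $\gamma<d+j$ the element $\zeta_\gamma$ is rational on $X$ if and only if it is rational on $X'$ over $F(Q)$. Now iterate; the function fields of the isotropic quadrics met on the way are purely transcendental and do not affect rationality.

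(2) This follows from Lemma \ref{lem:grass}(3).

(3) Take the image of $\theta(C;y,y)$ in $N(X\times Q\times Q)$, and replace each $l[x]$ in it by $\Phi[x]$. The difference of these two rational elements is
$$\sum_\gamma\zeta_\gamma\times\sum_{e\in C,\ e>d}\bigl(h[e+y]\times h[2\gamma-e-y]+h[2\gamma-e+y]\times h[e-y]\bigr).$$
Its coefficient at $h[x]\times h[x']$ is rational: multiply by $\Phi[x]$ and $\Phi[x']$ in the two factors and push forward to $X$. Hence the inner sum vanishes for $\gamma\in\Gamma$. So if $e\in C$ and $d<e+y<2\gamma-d$, then $2\gamma-e$ is an element of $C$ greater than $d$. This proves the symmetry.

The set $\Gamma_d(q_{c+w})$ is not empty by Lemma \ref{lem:grass}(1) and Springer's theorem. Since $S$ is a block of $q_{c+w}$, this set is $\{c\}$ by the symmetry just proved. Now apply (1).

(4), (5) Put $\alpha=\prod_{\gamma\notin\Gamma}\zeta_\gamma$. Multiply $\alpha$ by two, respectively three, copies of $[P]$ on $X\times Q^2$, respectively $X\times Q^3$, and push forward along $X$. By Lemma \ref{lem:grass}(1) this gives (5). In case (4) we get a rational cycle whose image in $N(Q^2)$ is $h[c+w-1]\times l[d+1]$ plus its transpose, modulo products of powers of $h$. The claim follows from Proposition \ref{prop:blocks}.
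\end{proof}

\begin{proposition}\label{prop:attach}
Let $S=(c\pm w)$ be a shell of class $r$ with $w\ge2$. Suppose that it is the top block of a color for $q_{m^-}$, but not for $q_m$. Then $\Gamma_{c-w}(q_m)=\{c,(c-w+m)/2\}$, and the translation of $S$ onto $(m-2w,m)$ preserves the blocks of $q_m$ and their colors. Moreover, either $m-w$ has class $r$, or
\begin{equation}\label{eq:attach}
m=c+2^{j+1}+w,\qquad\text{where } j=r-1,\ \text{ or }\ j<r-1\text{ and }w\le2^j.
\end{equation}
\end{proposition}
\begin{proof}
Put $d=c-w$ and apply Proposition \ref{prop:gamma}. We have $\Gamma_d(q_{m^-})=\{c\}$ by (3), and $\Gamma_d(q_m)$ has another element $\gamma$ by (4). By (1) and (3), the number $2\gamma-d$ is an endpoint of a block and exceeds $m^-$. So it equals $m$. The required translation is the composite of the reflections in $c$ and in $\gamma$.

Let $j$ be the class of $\gamma$. If $\gamma-2^j\le d$, then $0<\gamma-c<2^j$, and $m-w=2\gamma-c$ has the same class as $c$. Otherwise (2) gives $\gamma-2^j=c$, so $j<r$ and $m=c+2^{j+1}+w$. If $j<r-1$, then $\binom{c-2^j-1}{2^{j+1}}$ is odd. Since $c-2^j\notin\Gamma_d(q_m)$, part (2) forces $c-2^j\le d$.
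\end{proof}

\section{Rational elements in Morava K-theory}
In this section we obtain two criteria for a pair of labels to lie in one block. Throughout, $q$ is anisotropic of dimension $m$ with $2^n<m<2^{n+1}$ and $n\ge2$. We put $I=(m^*,m)$.

Let $\Kn=\Omega\otimes_{\mathbb L}\mathbb F_2[v_n^{\pm1}]$ be the algebraic Morava K-theory, see \cite{LM,GLPS}. We use only homogeneous elements and suppress the powers of $v_n$, which are determined by the degrees. Over an algebraic closure, $\Kn(Q)$ has the basis $h[x],l[x]$. Lifting through $\Omega$, we see that every monomial contained in a rational Chow class on a power of $Q$ is also contained in a rational element of $\Kn$.

A quadric of dimension $2^n-1$ has class $v_n$. All other quadrics of dimension $\le\dim Q$, and all linear subspaces of $Q$ of positive dimension, have class zero. Therefore the pairing given by the pushforward to the point is as follows: $\langle h[x],l[y]\rangle=1$ exactly for $x=y$; $\langle h[x],h[y]\rangle=1$ exactly for $x=y^*$; and $\langle l[x],l[y]\rangle=0$ unless $x=y=1$. Put
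$$k[x]=l[x]+h[x^*],\qquad x\in I.$$
For $x\in I$, pairing with $l[x]$ extracts the coefficient at $h[x]$, and pairing with $k[x^*]$ extracts the coefficient at $l[x]$. For $z<m^*$, the coefficient at $l[z]$ is extracted by $h[z]$.

The elements $h[x]$, $x\in I$, span a sum of Tate summands of the $\Kn$-motive of $Q$. Its orthogonal complement is called the \emph{kernel motive}. It has the basis $k[x]$ for $x\in I$ and $h[z],l[z]$ for $z<m^*$. Each $k[x]$ is the only element of this basis in its degree modulo $2^n-1$.

We use two results of Lavrenov and Sechin \cite[\S4]{LS} on anisotropic quadrics of dimension $<2^{n+1}-1$; for the first one see also \cite[\S3.5]{LSZ}.
\begin{enumerate}[label=(LS\arabic*)]
\item The class $l_0$ is not rational in $\Kn$.
\item The indecomposable summands of the Chow motive correspond bijectively to those of the kernel motive. Here $k[x]$ lies in the summand corresponding to the one that contains $l[x]$.
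\end{enumerate}

\begin{lemma}\label{lem:springer}
If $\dim(q_K)_{\an}=d$, then no $K$-rational element of $\Kn(Q)$ contains $l[x]$ with $x<d$.
\end{lemma}
\begin{proof}
Otherwise subtract the powers of $h$ from this element, and multiply by the power of $h$ that moves the least label to $d-1$. The other terms become rational, so $l[d-1]$ is rational. This contradicts (LS1) for $(q_K)_{\an}$.
\end{proof}

\begin{lemma}\label{lem:entry}
Let $x\ge y$ be labels in $I$. If $\langle\xi,k[x]\times k[y^*]\rangle\ne0$ for a rational $\xi\in\Kn(Q^2)$, then $x$ and $y$ lie in one block.
\end{lemma}
\begin{proof}
Put $a=(x-y)/2$ and $\xi'=\xi\cdot(1\times h^a)$. Since $h^ak[x^*]=k[y^*]$, the endomorphism of the kernel motive induced by $\xi'$ has eigenvalue $1$ on $k[x]$. Let $(d,d')$ be the top block of the color of the block containing $x$, and let $x^+$ be the translate of $x$ in it. An endomorphism of an indecomposable summand is nilpotent or invertible. So by (LS2) the eigenvalue on $k[x^+]$ is also $1$.

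Let $\eta$ be obtained by pairing the first factor of $\xi$ with $k[x^+]$. Then $h^a\eta$ contains $l[x^+]$. No power of $h$ contains $l[x^+]$, since $h^i=0$ for $i>\frac12\dim Q$ in our range of dimensions. So $\eta$ contains $l[x^+-2a]$. But $\eta$ is rational over the field of definition of $q_d$, whence $x^+-2a>d$ by Lemma \ref{lem:springer}. Translating back, we get the claim.
\end{proof}

For a rational $\Theta\in\Kn(Q^3)$ we write $\Theta(\alpha_1,\alpha_2,\alpha_3)=\langle\Theta,\alpha_1\times\alpha_2\times\alpha_3\rangle$. By Lemma \ref{lem:springer}, this value vanishes if two arguments are powers of $h$ and the remaining one is some $k[x]$.

\begin{proposition}\label{prop:descent}
Let $(u',u)$ be the shell containing $m^*+1$. A block of $q_{m^-}$ contained in $(u,u^*)$ does not break at $m$.
\end{proposition}
\begin{proof}
Let $x$ and $y$ be the largest and the least label of the block, and put $z=m-1$, so that $h[z]=1$. Over $F(Q)$ there is a rational cycle on $Q^2$ containing $h[x]\times l[y]$. Lifting it, we get a rational $\Theta\in\Kn(Q^3)$ containing $h[z]\times h[x]\times l[y]$. Then
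$$\Theta(l[z],l[x],k[y^*])=1,\qquad \Theta(k[z],l[x],l[y^*])=0.$$
The second equality follows from Lemma \ref{lem:springer}, because $l[x]$ and $l[y^*]$ are rational over the field of definition of $q_u$, while $z^*<u$.

Substitute $l[\,\cdot\,]=k[\,\cdot\,]+h[\,\cdot^*]$ in both equalities and add them. The terms $\Theta(k[z],k[x],k[y^*])$ and $\Theta(k[z],h[x^*],k[y^*])$ occur twice and cancel, so
$$\Theta(h[z^*],k[x],k[y^*])+\Theta(k[z],k[x],h[y])=1.$$
The reflection of the block $(m^-,m)$ in $2^n$ is a block inside $(u',u)$. Hence $x^*<u^*\le m^-$, and $z$ and $x^*$ lie in different blocks. Pairing one factor of $\Theta$ with a power of $h$ gives a rational element of $\Kn(Q^2)$. So the second summand vanishes by Lemma \ref{lem:entry}. Then the first one does not, and the same lemma shows that $x$ and $y$ lie in one block of $q$.
\end{proof}

\begin{proposition}\label{prop:triple}
Let $x\ge y$ be labels in $I$ and let $z<m^*$. If a rational cycle on $Q^3$ contains $h[x]\times h[y^*]\times l[z]$, then $x$ and $y$ lie in one block.
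\end{proposition}
\begin{proof}
For a lift $\Theta$ to $\Kn$ we have $\Theta(l[x],l[y^*],h[z])=1$. Substitute as above. By Lemma \ref{lem:springer} all terms except $\Theta(k[x],k[y^*],h[z])$ vanish, and Lemma \ref{lem:entry} applies.
\end{proof}

\section{Blocks along the generic splitting tower}
In this section we prove Theorem \ref{thm:necessary}. Fix an anisotropic form $q$ and put $\delta_r=\max(\Sigma(q)\cap[0,2^r])$. For $m\in\Sigma(q)$ let $B(m)$ consist of $\Sigma(q_m)$ and all endpoints of blocks of $q_m$. These sets increase with $m$. Put
$$\beta_r(m)=\max(B(m)\cap[0,2^r]).$$

\begin{proposition}\label{prop:fold}
The set $B(m)$ is stable under the maps $x\mapsto\|x\|_r$, $r\ge0$. Every block of $q_m$ of class $r$ has the color of a block centered at $2^r$.
\end{proposition}

It follows that for a block $(c\pm w)$ of $q_m$ of class $r$ we have
\begin{equation}\label{eq:fold}
\|x\|_r\le\beta_r(m)=2^r-w\qquad\text{for all }x\in B(m).
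\end{equation}
In particular $w\le2^r$, and a block containing a power of $2$ is centered at a power of $2$.

\begin{proposition}\label{prop:time}
Suppose that a color $C$ with top block $S=(c\pm w)$ of class $r$ breaks at $m$, where $2^n<m\le2^{n+1}$. Then $m=c+2^r+w$, and one of the following holds:
\begin{enumerate}
\item $c=2^n-2^r$;
\item $c>2^n$, the form $q_{\delta_n}$ has no block of class $r$, and $S$ is the only shell of color $C$ with center $\ge2^n$.
\end{enumerate}
\end{proposition}

We prove both propositions by a joint induction on $m$. The next two lemmas use them only up to the dimension occurring in their statements.

\begin{lemma}\label{lem:half}
Suppose that a block $(2^\rho\pm w)$ breaks at $m=b+w$, where $2^{\rho+1}$ divides $b$ and $\delta:=2^\rho-w<w$. Then $m^-=b+\delta$. Every block $(e\pm w)$ of the same color is cut into the blocks $(e-w,e-\delta)$ and $(e+\delta,e+w)$, which have the color of $(m^-,m)$, and translates of the blocks in $(b\pm\delta)$.
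\end{lemma}
\begin{proof}
By Lemma \ref{lem:refine} and Proposition \ref{prop:attach}, the interval $(b\pm w)$ is symmetric, and it is cut in the same way as $(e\pm w)$. So $m^-\ge b$, and $m^-\le b+\delta$ by \eqref{eq:fold} for $q_{m^-}$. The lowest block in $(2^\rho\pm w)$ is $(\delta,2^\rho-m^-+b)$. It contains $2^{\rho-1}$, so it is centered there. This gives $m^-=b+\delta$, and the rest follows.
\end{proof}

\begin{notation}
For given $n,s,\delta$ and $\rho<s$ we put
$$b_\rho=2^n+2^s-2^{\rho+1},\qquad S_\rho=(b_\rho-2^{\rho+1}+\delta,\ b_\rho-\delta).$$
The interval $S_\rho$ has center $b_\rho-2^\rho$ and radius $2^\rho-\delta$, and $S_{\rho-1}=(b_\rho+\delta,\,b_\rho+2^\rho-\delta)$.
\end{notation}

Fix $n$ and a shell $(u',u)$ with $u\le2^n$. For $u\le m<u'^*$, call a block of $q_m$, or its color, \emph{exposed} if no block of this color meets $(u,u^*)$. A block that meets $(u,u^*)$ is contained in it by Lemma \ref{lem:excellent}. So by Lemma \ref{lem:refine}, a block that is not exposed never contains an exposed block of a larger form in the tower.

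\begin{lemma}\label{lem:chain}
Let $u^*<m<u'^*$, and let $S$ be the top block of an exposed color of $q_m$, lying above $u^*$. Put $\delta=2^n-u$. Then $(u',u)=S_{s-1}$ and $S=S_r$ for some $r+2\le s\le n$, and $S_{s-1}$ is a block of $q_{\delta_n}$. Moreover, the shell $S_{r+1}$ breaks at the upper end of $S$. Just before that it is the top block of its color, and this color contains a block with lower end $u'$.
\end{lemma}
\begin{proof}
The reflection $S^*$ of $S$ in $2^n$ is an exposed block properly contained in $(u',u)$. We follow the block containing $S^*$ from dimension $u$ to dimension $m$. It is always exposed.

At first this block is $(u',u)$. Until it breaks, it is the top block of its color, because the shells in $(u^*,m)$ are shorter. After it breaks, the top block of the new color is a shell above $u$, hence above $u^*$. So the break happens in a dimension greater than $2^n$, and Proposition \ref{prop:time} gives $(u',u)=S_{s-1}$ with $s\le n$.

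We continue by descending induction on $\rho$, with the following hypothesis, which holds for $\rho=s-1$. The block containing $S^*$ has a color with top block $S_\rho$; this color contains the block centered at $e_\rho=2^n-2^s+2^\rho$, whose lower end is $u'$; and from now on no block meeting $(b_\rho\pm\delta)$ is exposed.

As long as this color has not broken, the dimension $x\le m$ satisfies $\|x\|_\rho\le\delta$ and $x<u'^*=b_\rho+2^{\rho+1}-\delta$. Hence $x\le b_\rho+\delta$, and $S_\rho$ remains the top block. If the color survives up to $m$, then $S=S_\rho$ and we are done. Otherwise it breaks at $b_\rho+2^\rho-\delta$ by Proposition \ref{prop:time}. One of the pieces is exposed, so its translate in the interval centered at $b_\rho$ does not meet $(b_\rho\pm\delta)$. Therefore $\delta<2^\rho-\delta$.

By Lemma \ref{lem:half}, the new top shell is $S_{\rho-1}$, all exposed pieces have its color, and so does the block centered at $e_{\rho-1}$. The blocks in $(e_\rho\pm\delta)$ are not exposed. As $e_\rho^*=b_{\rho-1}$, Lemma \ref{lem:excellent} shows that no block meeting $(b_{\rho-1}\pm\delta)$ is ever exposed. This is the hypothesis for $\rho-1$.
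\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:time}]
Since $S$ breaks, Proposition \ref{prop:attach} gives $m-2w<m^-$. By \eqref{eq:fold} for $q_{m^-}$, the number $m-w$ does not have class $r$. So \eqref{eq:attach} holds. In particular $m$ is not divisible by $2^{r+1}$, whence $m<2^{n+1}$. Also $n\ge2$, and $m<c+2^r$ if $j<r-1$.

If $c<2^n$, then $c+2^r\le2^n<m$. So $j=r-1$, and $c+2^r=2^n$ because $w\le2^r$. This is case (1).

Let $c\ge2^n$, and let $(u',u)$ be the shell containing $m^*+1$. A shell containing $2^n$ is centered at $2^n$ and ends at or below $m^-$, so $u\le2^n$. We also have $m^-<m\le u'^*$. By Proposition \ref{prop:descent} the color $C$ is exposed, and Lemma \ref{lem:chain} for $q_{m^-}$ gives $S=S_r$. The same lemma applies to any other shell of color $C$ with center $\ge2^n$, in the dimension where that shell appears; comparing radii, we see that it equals $S$. Since $S_{s-1}$ is a block of $q_{\delta_n}$, so is $(\delta,2^s-\delta)$. Hence $q_{\delta_n}$ has no block centered at $2^r$, and so no block of class $r$. This proves (2).

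It remains to exclude $j<r-1$. Write $S_{r+1}=(c'\pm w')$ and $d=c'-w'$. By Proposition \ref{prop:attach}, $\Gamma_d(q_{c+w})=\{c',c'+2^r\}$. Any further element $\gamma$ of $\Gamma_d(q_m)$ satisfies $0<\gamma-c'-2^r\le2^j$. Then $\binom{\gamma-2^{r-1}-1}{2^{r-1}}$ is odd and $c'<\gamma-2^{r-1}<c'+2^r$, contradicting Proposition \ref{prop:gamma}(2). So there is no further element, and by Proposition \ref{prop:gamma}(5) a rational cycle $\Theta$ on $Q_m^3$ contains
$$h[c+w-1]\times h[c'+w'-1]\times l[c'-w'+1].$$
Take the coefficient of $h[c+w-1]$ in the first factor, and keep the labels below $c-w$ in the other two. This is a rational cycle on $Q_{c-w}^2$. By Lemma \ref{lem:chain}, the blocks $S_{r+1}$ and $(u',u'+2w')$ of $q_{c-w}$ have the same color. Since $u'+2w'=(c-w)^*$, it follows that $\Theta$ contains
$$h[c+w-1]\times h[(c-w+1)^*]\times l[u'+1].$$
Finally, $u'+1<m^*$ because $m<c+2^r=b_r$. By Proposition \ref{prop:triple}, the interval $S$ is a block of $q_m$, a contradiction.
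\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fold}]
By Lemma \ref{lem:excellent} and the induction hypothesis, it suffices to treat the endpoints and the blocks of $q_m$ lying inside blocks of a color $C$ that breaks at $m$. Let $S=(c\pm w)$ be its top block, of class $r$. We may assume that the colors with a higher top block have been treated.

Put $\delta=2^r-w$ and $b=c+2^r$, so that $m=b+w$. Let $e\in C$ have class $\rho$, and let $|y|<w$. Then $e+y\in B(m)$ if and only if $b-|y|$ and $b+|y|$ lie in $B(m)$. In that case $b+|y|\le m^-\le b+\delta$ by \eqref{eq:fold} for $q_{m^-}$. So $b-|y|\ge c+w$, and this endpoint has been treated. Since $2^{r+1}$ divides $b$ and $|y|<2^r$, we get $\|y\|_i\in B(m)$ for all $i$.

For $i<\rho$ we have $\|e+y\|_i=\|y\|_i$. For $i\ge\rho$ we have $\|e+y\|_i=\|e\|_i\pm y$. By the induction hypothesis, the interval with center $\|e\|_i$ and radius $w$ is a block of $q_{m^-}$ of class $\rho$, hence of color $C$. So $\|e+y\|_i\in B(m)$ in both cases.

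Now consider a block of $q_m$ centered at $e+y$. If $y=0$, it has the color of the block centered at $2^\rho\in C$. Otherwise it has the class and the color of the block centered at $b-|y|$. If the latter lies above $S$, it has been treated. If not, it equals $(b-w,b-\delta)$, so $|y|=2^{r-1}$. It then has the color of the block centered at $2^r-|y|=2^{r-1}$.
\end{proof}

We say that $r$ \emph{narrows at} $m$ if $m^-\ge\delta_r$ and $\beta_r(m)>\beta_r(m^-)$. This means that a block containing $2^r$ breaks and acquires an endpoint $\le2^r$.

\begin{proposition}\label{prop:narrow}
Suppose that $r$ narrows at $m$, where $2^n<m\le2^{n+1}$. Then $2^r$ lies in a block $(\delta,2^s-\delta)$ of $q_{\delta_n}$ with $r<s\le n$, and $m=b_r+2^r-\delta$. For all $x\in\Sigma(q)$ with $x\ge m$ we have
$$2^r-\beta_r(x)=2^n-\beta_n(x).$$
\end{proposition}
\begin{proof}
By Proposition \ref{prop:time}, a shell centered at $2^n$ does not break in dimensions $\le2^{n+1}$. So $2^r$ lies in a block of $q_{\delta_n}$, and this block has the stated form.

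When it first breaks, case (1) of Proposition \ref{prop:time} holds. Indeed, in case (2) the top block $S$ of its color is the only shell of this color with center $\ge2^n$. So when $S$ appeared, it replaced a top block $S'$ with center $<2^n$, and $S'$ is a block of $q_{\delta_n}$. Apply Proposition \ref{prop:attach} to $S'$. The alternative \eqref{eq:attach} would put the center of $S$ at or below $2^n$. So $S$ and $S'$ have the same class, which contradicts (2).

Thus $(\delta,2^s-\delta)$ breaks at $b_{s-1}+2^{s-1}-\delta$. If $r<s-1$, then Lemma \ref{lem:half} applies, and $2^r$ now lies in the block $(\delta,2^{s-1}-\delta)$, which has the color of the shell $S_{s-2}$. By Proposition \ref{prop:time}(2), this shell is still the top block when the color breaks, and the break happens at $b_{s-2}+2^{s-2}-\delta$. Continuing, we see that $\beta_r$ equals $\delta$ until $(\delta,2^{r+1}-\delta)$ breaks at $b_r+2^r-\delta$.

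In this dimension the interval $(\delta,2^{r+1}-\delta)$ is cut like the symmetric interval centered at $b_r$. Let $i$ be the class of $b_r$. By Proposition \ref{prop:fold}, either $2^r$ and $2^i$ are both endpoints, or they are centers of blocks of the same color. By Lemma \ref{lem:refine}, from then on $2^r-\beta_r(x)=2^i-\beta_i(x)$. Here $i=n$ if $r=s-1$, and $i=r+1$ otherwise, so the displayed formula follows by descending induction on $r$. Since $n$ does not narrow in dimensions $\le2^{n+1}$, neither does $r$ a second time. Hence $m=b_r+2^r-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Put $t_r=n$ if $r$ first narrows in a dimension from $(2^n,2^{n+1}]$, and $t_r=\infty$ if it never narrows. We call $(\delta,t)$ \emph{the datum of} $q$. By Proposition \ref{prop:narrow} we have $t_r>r$ and $\delta_{r,n}=\beta_r(\delta_{n+1})$ for $r\le n+1$. Moreover, in $(2^n,2^{n+1}]$ the number $r$ can narrow only at $b(r,n)+2^r-\delta_{r,n-1}$.

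If $x\in\Sigma(q)$, then $\|x\|_r\le\beta_r(x)$ by Proposition \ref{prop:fold}. So $x\in\Sigma(\delta,t)$.

Conversely, let $x\notin\Sigma(q)$ have the right parity, with $2^n<x\le2^{n+1}$. If $x>\dim q$, then $\|x\|_r>\delta_{r,n}$ for large $r$. Otherwise $x$ lies in a shell $(c\pm w)$ of class $r\ge1$, and $\|x\|_r>2^r-w=\beta_r(c+w)$. If $c=2^r$, then $n\le r$ and this number is $\delta_r=\delta_{r,n}$. If $c\ne2^r$, the shell lies in $(2^n,2^{n+1})$ and $r<n$. Then either $\beta_r(c+w)=\delta_{r,n}$, or $\beta_r(c+w)=\delta_{r,n-1}$ and $r$ narrows at $b(r,n)+w>c+w$. In the last case $b(r,n)\ge c+2^r>x$. In all cases $x\notin\Sigma(\delta,t)$.

So $\Sigma(q)=\Sigma(\delta,t)$. Condition (a) is now clear, and (c) follows from Proposition \ref{prop:narrow}. If $\delta_r=\delta_{r+1}$, an endpoint in $(\delta_r,2^r]$ also lies in $(\delta_{r+1},2^{r+1}]$, which gives (b).
\end{proof}

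\section{Forms with a prescribed datum}
In this section we prove Theorem \ref{thm:realization} and Corollary \ref{cor:count}. We say that $q$ \emph{specializes} to $q'$ if, up to hyperbolic planes, they are the values of a quadratic bundle on a smooth connected $\mathbb Q$-variety at the generic point and at some field-valued point.

\begin{lemma}\label{lem:special}
If $q$ specializes to $q'$, then $\Sigma(q')\subset\Sigma(q)$. For $m\in\Sigma(q')$, the set $B(m)$ of $q'$ is contained in that of $q$.
\end{lemma}
\begin{proof}
For $m>0$, replace the base by the bundle of totally isotropic subspaces $U$ with $\dim U^\perp/U=m$. The form on $U^\perp/U$ is anisotropic at the generic point of the given fiber, hence at the generic point of the total space. These two forms agree with $q'_m$ and $q_m$ up to purely transcendental extensions. Rational cycles specialize \cite[\S20.3]{Ful}, so each block of $q_m$ lies in a block of $q'_m$.
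\end{proof}

We use the following construction of generic forms. Consider a class of forms defined by finitely many equalities in the Witt ring between sums and products of diagonal forms and Pfister forms. A congruence modulo $I^t$ is such an equality once we add a sum of scalar multiples of $t$-fold Pfister forms. Given finitely many members of the class, we pad them with hyperbolic forms, so that all dimensions and numbers of summands agree.

The entries of all forms involved are then coordinates on a torus over $\mathbb Q$, and the equalities say that certain forms are hyperbolic. Take the fiber product over the torus of the schemes of their maximal totally isotropic subspaces. It is smooth, and reflections permute its connected components transitively. So every given member defines a point of any fixed component. The generic point of this component gives \emph{a member of the class that specializes to all the given ones}, together with the auxiliary forms.

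\begin{lemma}\label{lem:congruence}
Let $q\equiv\varphi+\pi\psi\pmod{I^t}$, where $\pi$ is an $r$-fold Pfister form, $r<t\le\infty$ (with $I^\infty=0$), $\dim\psi$ is even and $\dim\varphi=\delta<2^r$. If $m\in\Sigma(q)$ and $m+\delta<2^t$, then $\beta_r(m)\le\delta$.
\end{lemma}
\begin{proof}
By the Arason--Pfister theorem, $q_m-\varphi$ is hyperbolic over the function field of $\pi$. So it is a multiple of $\pi$ \cite[\S23]{EKM}. It lies in $I^{r+1}$, so the cofactor may be chosen of even dimension. Hence $q_m$ is a specialization of the form $g=\varphi\perp\pi\otimes\psi$ with generic entries and with $\dim\psi$ even and large.

All $x\in\Sigma(g)$ satisfy $\|x\|_r\le\delta$. Specializing, we see that $\Sigma(g)$ contains $2^{r+1}a+\delta$ and $2^{r+1}(a+1)-\delta$ for some $a$ with $2^{r+1}a>m$. So $g$ has a shell of class $r$ and radius $2^r-\delta$ above $m$. Now apply \eqref{eq:fold} and Lemma \ref{lem:special}.
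\end{proof}

Fix a regular admissible datum $(\delta,t)$. Let $\mathcal C_n$ be the class of forms $q$ of parity $\varepsilon$, given together with scalars $a_1,\dots,a_n$, such that for each $r\le n$ with $w_r\ge2$
\begin{align*}
q&=\varphi_r+\pf{a_1,\dots,a_r}\psi_r\ \text{ in the Witt ring} &&\text{if } t_r>n,\\
q&\equiv\varphi_r+\pi_r\psi_r\pmod{I^{t_r}} &&\text{if } t_r\le n.
\end{align*}
Here $\dim\varphi_r=\delta_r$, $\dim\psi_r$ is even, and $\pi_r$ is some $r$-fold Pfister form.

\begin{proposition}\label{prop:construct}
For each $n\ge0$ there is an anisotropic $q^{(n)}\in\mathcal C_n$ of dimension $2^{n+1}-\varepsilon$ with the following properties. Its datum $(\delta',t')$ satisfies $\delta'_r=\delta_r$ for $r\le n$; moreover $t'_r=t_r$ if $t_r\le n$, and $t'_r=\infty$ otherwise. The form $\pf{a_1,\dots,a_n}$ is anisotropic over the generic splitting field of $q^{(n)}$.
\end{proposition}
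\begin{proof}
The case $n=0$ is trivial. Suppose that $q^{(n-1)}$ has been constructed. By Theorem \ref{thm:necessary} and (a), its pattern contains $\delta_n$. The following forms belong to $\mathcal C_n$:
\begin{enumerate}[label=(\roman*)]
\item the form $q^{(n-1)}_{\delta_n}$;
\item the forms $\varepsilon\langle1\rangle$ and $\pf{a_1,\dots,a_{n+1}}-\varepsilon\langle1\rangle$, where the $a_i$ are indeterminates.
\end{enumerate}
For each $r$ with $t_r=n$ we construct one more member $\chi_r$, which is anisotropic and satisfies $\dim\chi_r<2^{n+1}$ and $\|\dim\chi_r\|_r>\delta_r$.

We have $w_n\le1$ and $w_r\ge2$. Let $\rho$ be maximal with $\delta_\rho=\delta_r$, so $r\le\rho<n$. The shell of $q^{(n-1)}$ starting at $\delta_r$ is centered at $2^\rho$. Let $\varphi$ be the form of dimension $2^{\rho+1}-\delta_r$ in the tower of $q^{(n-1)}$, defined over a field $L$, and put $\sigma=\pf{a_1,\dots,a_{r-1}}$. The form $\varphi\perp y\sigma$ over $L(y)$ is anisotropic of dimension $c+w_r$, where $c=2^{\rho+1}-2^{r-1}$. Its function field $L'$ is purely transcendental over $L$. So its first Witt index $i$ is at most $2^{r-1}$.

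We claim that $i<w_r$. Otherwise the top shell contains $c$ and has its center in $(c-2^{r-1},c]$. Since a shell of class $j$ has radius at most $2^j$, it must be $(c\pm w_r)$. By \eqref{eq:fold}, the pattern then avoids $2^{r-1}+\varepsilon$. But this is the anisotropic dimension of $\varphi\perp y\sigma$ over $E(y)$, where $E$ is the generic splitting field of $\varphi$. The claim follows.

Adjoin indeterminates $a'_r,\dots,a'_n$ to $L'$ and put
$$\chi_r=(\varphi\perp y\sigma\otimes\pf{a'_r,\dots,a'_n})_{\an},\qquad \dim\chi_r=2^n+2^{\rho+1}-2^r+(w_r-2i).$$
Since $|w_r-2i|<w_r$, the dimension is as required. We check that $\chi_r\in\mathcal C_n$ for the scalars $a_1,\dots,a_{r-1},a'_r,\dots,a'_n$. There is no condition with index $n$. The added summand lies in $I^n$ and is an even multiple of the Pfister form on the first $j$ scalars for all $j<n$. So the conditions with $t_j\le n$ or $j<r$ are inherited from $\varphi$. By (b) the remaining indices satisfy $j>\rho$, and for them $\dim\varphi\le\delta_j$.

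Take a member of $\mathcal C_n$ that specializes to the forms (i), (ii) and all $\chi_r$. By (ii) its pattern contains $2^{n+1}-\varepsilon$, and $\pf{a_1,\dots,a_n}$ stays anisotropic over its generic splitting field. Let $q^{(n)}$ be the form of dimension $2^{n+1}-\varepsilon$ in its tower. By (i) and Lemma \ref{lem:congruence}, $\delta'_r=\delta_r$ for $r\le n$.

A number $r$ with $w_r\le1$ cannot narrow. If $t'_r<\infty$, then $r$ first narrows in a dimension $\le2^{t'_r+1}-2^r-\delta_r$. So Lemma \ref{lem:congruence} gives $t'_r\ge t_r$ if $t_r\le n$, and $t'_r=\infty$ otherwise. If $t_r<n$, then $r$ narrows for $q^{(n-1)}$ at $b(r,t_r)+w_r$, which is at most $\delta_n$ by (c). So $t'_r\le t_r$ by (i) and Lemma \ref{lem:special}. If $t_r=n$, the form $\chi_r$ shows that $t'_r\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
Let $m=\max\Sigma(\delta,t)$. If the datum is regular, take $n$ with $2^n\ge m$. By Theorem \ref{thm:necessary} and Proposition \ref{prop:construct}, the pattern of $q^{(n)}_m$ is $\Sigma(\delta,t)$.

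Suppose that $m\le32$ and $w_n\ge2$ for some $n=t_r$. By (c) we have $n\le4$ and $w_n+2\le2^r-\delta_r$. By (a) we have $w_n=\|\delta_n\|_r\le\delta_r$. Hence $r=3$, $n=4$, and $(\delta_3,w_4)$ is $(2,2)$, $(3,3)$ or $(4,2)$. Then $\delta_2=\delta_3$, condition (c) gives $t_1=t_2=\infty$, and (a) gives $\delta_1=2-\varepsilon$. So $\Sigma(\delta,t)$ is an initial segment of, respectively,
\begin{gather*}
\{0,2,14,18,22,26,30,32\},\qquad\{1,3,13,19,21,27,29,31\},\\
\{0,2,4,12,14,18,20,22,26,28,30,32\}.
\end{gather*}
It therefore suffices to find forms of dimension $32-\varepsilon$ with non-regular data and $\delta_3=2,3,4$.

Consider the three classes of forms $q\equiv\eta+\pi(\langle y\rangle+\psi)\pmod{I^5}$. In the first class $\eta=0$, $\pi$ is a $1$-fold Pfister form and $\psi\in I^3$. In the other two, $\eta=\langle-y\rangle$ or $\eta=\langle-y,z\rangle$, $\pi$ is a $2$-fold Pfister form and $\psi\in I^2$. Modulo $I^4$ the form $q$ is congruent to $\eta+y\pi$, which has anisotropic dimension at most $2,3,4$, respectively. So $\delta_3(q)\le2,3,4$. If $\dim q_{\an}\le16$, then $q-\eta$ is zero or an odd multiple of $\pi$, as in Lemma \ref{lem:congruence}. Hence $15,16\notin\Sigma(q)$, that is, $w_4(q)\ge2$.

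The classes contain anisotropic forms of dimensions $2,3,4$ (take $\psi=0$) and $32-\varepsilon$ (take $\pi$ hyperbolic). They also contain anisotropic forms of dimensions $22,21,22$. Namely, let $\pi$ and $z$ be generic. For $\langle y\rangle+\psi$ take an $11$-dimensional subform of an anisotropic $12$-dimensional form from $I^3$ in the first case, and a generic $5$-dimensional form in the other two. A member that specializes to all these forms has $\delta_3=2,3,4$ and $t_3=4$. So its datum is not regular, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Let $2^n<m\le2^{n+1}$. An admissible datum with maximum $m$ has $\delta_r=m$ for $r>n$, and its finite $t_r$ are at most $n$. So Theorem \ref{thm:necessary} gives $P(m)\le n^n\prod_{r\le n}2^r$.

For the lower bound put $w_r=\varepsilon$ for $r<20$ and for $r=n$, and put $\delta_r=m$ for $r>n$. For $20\le r<n$ choose successively $w_r\equiv\varepsilon\pmod2$ such that
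$$2\le w_r\le y_r:=2^r/r^2,\qquad \|w_r\|_\rho\le\delta_\rho\ \text{ for all }\rho<r.$$
An index $\rho\ge20$ excludes at most $2y_r/\rho^2$ values, and the smaller ones exclude none. So at least $y_r/4$ choices remain. Put $t_r=n$ if $20\le r<n$ and $2^n+w_r\le m$, and $t_r=\infty$ otherwise.

For $20\le r<n$ we have $b(r,n)=2^n$, and $\Sigma(\delta,t)$ contains all integers of the right parity in $(2^n,m]$. Thus the datum is admissible and regular. Different choices give different patterns, so Theorem \ref{thm:realization} yields $P(m)\ge\prod_{20\le r<n}2^{r-2}/r^2$. The logarithms of both bounds are $n^2/2+O(n\log n)$.
\end{proof}

\end{document}
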